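\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
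\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}

\title[The algebraic hull of a flat bundle]{The algebraic hull of a flat bundle\\ over an affine invariant submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the algebraic hull of the $\GL_2^+(\R)$-action on every flat vector bundle, over any local field, on an affine invariant submanifold. This extends the theorem of Eskin, Filip and Wright on the Kontsevich--Zorich cocycle, and requires neither a Hodge structure nor integrability. We also remove the compact factors from their theorem on hulls of submanifolds and extend it to all semisimple real flat bundles.
\end{abstract}

\maketitle

\section{Introduction}

Orbit closures for the action of $\GL_2^+(\R)$ on a stratum of Abelian differentials are linear in period coordinates, by work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, and algebraic, by work of Filip \cite{Fi2}. They are called affine invariant submanifolds. Every flat vector bundle over one of them defines a cocycle, by parallel transport along orbits. The cohomology of the underlying surfaces gives the Kontsevich--Zorich cocycle, but there are many others: for instance, each linear representation of the mapping class group gives one.

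The algebraic hull of such a cocycle records which linear-algebraic structures it preserves measurably. Eskin, Filip and Wright \cite{EFW} computed the hull of the Kontsevich--Zorich cocycle in terms of monodromy. They also showed that it is inherited, up to finite index and compact factors, by all submanifolds outside a finite union of proper ones, and they deduced finiteness theorems for orbit closures.

Their computation rests on Filip's theorem that measurable invariant subbundles are polynomial in period coordinates \cite{Fi1}. That theorem obtains regularity from the variation of Hodge structure, and polynomiality from the finiteness of the Lyapunov exponents. A general flat bundle carries no Hodge structure, need not be semisimple, and can have a non-integrable cocycle. We show, by a different method, that its invariant subbundles are just as rigid, and we compute its hull.

Among later developments, Baron \cite{Bar} extends Filip's results on the Kontsevich--Zorich cocycle to products of strata, again using Hodge theory, and Baldi and Urbanik \cite{BU} give an effective proof of the finiteness theorem of \cite{EFW}. A study of the Kontsevich--Zorich hull by means of flow groups is reported to be in progress in \cite{SY}.

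\head{Detailed statements.}
Let $V$ be a flat bundle over an affine invariant submanifold $\cM$. Write $A_V=A_V(\cM)$ for its algebraic hull and $G_V$ for the Zariski closure of its monodromy. Let $T\cM\subset H^1_{rel}$ be the real flat bundle whose complexification is tangent to $\cM$, and let $p:H^1_{rel}\to H^1$ be the projection to absolute cohomology. The tautological plane at $(X,\omega)$ is the span of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ in $T\cM$.

\begin{thm}\label{T:hull}
Let $V$ be any flat vector bundle over $\cM$, with coefficients in a local field $k$.
\begin{enumerate}
\item[(i)] If $k=\R$, then $A_V$ is the image in $\GL(V)$ of the stabilizer of the tautological plane in $G_{V\oplus T\cM}$. In particular $A_V=G_V$, unless the projectivized monodromy of $p(T\cM)$ factors through a surjection of real algebraic groups $G_V\to\PSp(p(T\cM))$.
\item[(ii)] If $k$ is non-archimedean, then $A_V=G_V$.
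\end{enumerate}
\end{thm}

Complex bundles are covered by (i), as real bundles. If $V$ contains $T\cM$, for example if $V=H^1_{rel}$, then $G_{V\oplus T\cM}=G_V$ and (i) is the formula of \cite[Thm.~1.1]{EFW}.

Theorem \ref{T:hull} follows from a rigidity statement. Let $\Gr^\circ$ be the variety of $2$-planes in a fiber of $T\cM$ on which the intersection form is nondegenerate. The tautological plane defines a map $\tau:\tM\to\Gr^\circ(\R)$ on the universal cover of $\cM$.

\begin{thm}\label{T:rigid}
Let $V$ be as above, and let $E\subset V$ be a measurable subbundle which is parallel along $\GL_2^+(\R)$-orbits. If $k=\R$, then $E=R\circ\tau$ almost everywhere, where $R$ is a $G_{V\oplus T\cM}$-equivariant regular map from $\Gr^\circ$ to the Grassmannian of $V$. If $k$ is non-archimedean, then $E$ agrees almost everywhere with a flat subbundle.
\end{thm}

Our last theorem compares the hull of $\cM$ with the hulls of its submanifolds.

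\begin{thm}\label{T:limit}
Let $V$ be a real flat bundle over $\cM$ which is either semisimple or a flat subbundle of $H^1_{rel}$. There is a finite union $\cB$ of proper affine invariant submanifolds of $\cM$ such that $A_V(\cM')$ has finite index in $A_V(\cM)$ for every affine invariant submanifold $\cM'\subset\cM$ not contained in $\cB$.

``Finite index'' cannot be replaced by equality, even for $V=H^1$.
\end{thm}

For subbundles of $H^1$ and $H^1_{rel}$, this rules out the loss of compact factors which is allowed in \cite[Thm.~1.3 and Rem.~5.1]{EFW}. We have not proved Theorem \ref{T:limit} for general non-semisimple bundles.

\head{An application.}
The case of compact monodromy gives the following.

\begin{cor}\label{C:dense}
Let $\pi_1(\cM)\to K$ be a homomorphism with dense image in a compact connected Lie group. Then $\pi_1(\cM')$ also has dense image, for all $\cM'$ not contained in a certain finite union of proper affine invariant submanifolds.
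\end{cor}

On the principal stratum, this applies to the $\mathrm{SO}(3)$ quantum representations of prime level at least $5$, whose images are dense in the projective unitary group \cite{LW}. So outside such a finite union, the affine group of each Veech surface has dense image. Compare \cite{EF}, where images of fundamental groups of subvarieties of moduli space are shown to be infinite.

\head{Method.}
An invariant line bundle $L$ is locally a measurable function on the lines of the projective space $\bP(T\cM)$. For a point $q$ of this space, let $Y(q)$ be the span of $L$ over the lines through $q$. A version of Hopf's argument shows that $L$ is in turn the intersection of the spaces $Y(q)$ along a line. Sections of each of $L$ and $Y$ can therefore be built from integrals of sections of the other. Each integration gains half a derivative, so $L$ is as differentiable as we like on some open set. Rationality then follows by projective geometry.

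Several ingredients are borrowed. The half derivative is the classical smoothing property of the X-ray transform, or of velocity averages \cite{GLPS}. The step from differentiable to rational adapts an argument of Timorin \cite{Tim}, and the non-archimedean case uses the technique by which J\'arai \cite{Ja} deduces continuity from measurability. The passage from rationality to the hull, and the use of limit measures in Section \ref{S:limits}, follow \cite{EFW}.

\head{Organization.}
Section \ref{S:hulls} gives background. Section \ref{S:stable} contains the dynamical argument, and Section \ref{S:compute} proves Theorems \ref{T:hull} and \ref{T:rigid}. Section \ref{S:limits} proves Theorem \ref{T:limit} and Corollary \ref{C:dense}. The appendix proves the regularity theorem for measurable functions of lines.

\section{Algebraic hulls}\label{S:hulls}

\head{Flat bundles.}
We regard $\cM$ as a connected orbifold, properly immersed in a stratum (see \cite{SY}), and we allow it to be replaced by a connected finite cover. Let $\Gamma$ be its orbifold fundamental group. A flat bundle is a finite-dimensional representation of $\Gamma$, and we use the same letter for the bundle and its fiber.

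The universal cover $\cG$ of $\GL_2^+(\R)$ acts on $\tM$ and commutes with $\Gamma$. If $\Gamma$ acts on a space $F$, an \emph{invariant section} with values in $F$ is a measurable $\Gamma$-equivariant map $\tM\to F$ which is constant on $\cG$-orbits. Taking $F$ to be the Grassmannian of $V$ gives the invariant subbundles. Sections are defined almost everywhere, and we take them to be strictly invariant on an invariant conull set \cite[Prop.~B.5]{Zi}.

Fix an $\SL_2(\R)$-invariant probability measure $\mu$ of Lebesgue class on $\cM$, namely the product of the affine measure on the area one locus with a positive probability density for the area.

\head{The hull.}
A tensor construction on $V$ is a bundle obtained from $V$ by sums, duals, tensor products, and symmetric and exterior powers. The algebraic hull $A_V$ at a point $m$ is the subgroup of $\GL(V)$ which stabilizes the fibers at $m$ of all invariant line subbundles of tensor constructions. Equivalently, it is the smallest algebraic group to which the cocycle can be measurably reduced \cite[Def.~2.2 and App.~B]{EFW}. We will use Chevalley's theorem that every algebraic subgroup of $\GL(V)$ is the stabilizer of a line in a tensor construction.

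\head{The tangent bundle.}
Write $T$ for the fiber of $T\cM$ and $\langle\cdot,\cdot\rangle$ for the intersection form on it. The kernel of this form is $T\cap\ker p$ \cite{AEM}. The real and imaginary parts of the periods give a local diffeomorphism $(x,y):\tM\to T\times T$. The area is $\langle x,y\rangle$, and $\tau$ is the span of $x$ and $y$. We need the following facts on monodromy, which build on \cite{Fi3}.

\begin{thm}[{\cite[Thm.~4.5, Rem.~4.6, Prop.~4.7]{EFW}}]\label{T:mono}
The identity component of $G_T$ is the group $U\rtimes\Sp(p(T))$, where $U=\Hom(p(T),T\cap\ker p)$, of all automorphisms of $T$ which preserve the form and fix its kernel pointwise. Some element of $\Gamma$ acts on $p(T)$ as a nontrivial unipotent.
\end{thm}

In particular $G_T$ acts transitively on $\Gr^\circ$.

\section{Invariant bundles along stable leaves}\label{S:stable}

\subsection{Setup}
Let $g_t(x,y)=(e^tx,e^{-t}y)$ and $u_s(x,y)=(x+sy,y)$. Let $P$ be the group of maps $(x,y)\mapsto(\alpha x,\beta y+\gamma x)$ with $\alpha,\beta>0$. We lift all of these to $\cG$.

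We use two foliations of $\tM$. The \emph{stable} leaf through $(x,y)$ is locally the set of points $(x,y+v)$ with $\langle x,v\rangle=0$. The group $P$ permutes these leaves. The \emph{horocycles} are the orbits of $u_s$. Put $f_t=g_t$ for the first foliation and $f_t=g_{-t}$ for the second.

A \emph{box} is a relatively compact foliation chart whose plaques are convex in period coordinates. In a box, $m$ will denote a random point for normalized Lebesgue measure. Further points $m',m_1,m_2,\dots$ are chosen independently in the plaque of $m$, according to the conditional measure. Thus all these points have the same law, and they are independent given the plaque.

Lengths are measured in the $\Gamma$-invariant Finsler metric of \cite{AGY}. The norm of a tangent vector $\xi$ is the supremum of $|\xi(c)|/|x(c)+iy(c)|$ over saddle connections $c$.

\begin{lem}\label{L:contract}
Almost surely, the length of the segment $f_t[m,m']$ tends to $0$ as $t\to+\infty$.
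\end{lem}

\begin{proof}
For horocycles, $g_{-t}u_s=u_{e^{-2t}s}g_{-t}$ and the horocycle flow has speed at most $1$. For stable leaves, the image under $g_t$ of a tangent vector $(0,v)$ has norm $\sup_c|v(c)|/|e^{2t}x(c)+iy(c)|$, which is nonincreasing in $t$. By Forni \cite{Fo}, the Kontsevich--Zorich exponents on the symplectic orthogonal of $\tau$ are less than $1$. Hence, at almost every point, this norm tends to $0$ whenever $\langle x,v\rangle=0$. Almost surely this holds at almost every point of $[m,m']$, and dominated convergence finishes the proof.
\end{proof}

\subsection{The Hopf argument}

\begin{lem}\label{L:hopf}
Let $\Gamma$ act by homeomorphisms on a separable metrizable space $F$. Let $\delta_n(u,v)$ be a continuous $\Gamma$-invariant function of $(n,u,v)\in\tM\times F\times F$ which vanishes when $u=v$. For any invariant section $\sigma$ with values in $F$,
\[
\delta_{f_tm}(\sigma(m),\sigma(m'))\longrightarrow0\quad\text{in probability.}
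\]
\end{lem}

\begin{proof}
By Lusin's theorem there is a compact set in $\cM$, of measure close to $1$, on whose preimage $K$ the map $\sigma$ is continuous. Since $f_t$ preserves $\mu$, both $f_tm$ and $f_tm'$ lie in $K$ with probability close to $1$, uniformly in $t$. By cocompactness, $\delta_n(\sigma(n),\sigma(n'))$ is uniformly small when $n,n'\in K$ are close. Now use Lemma \ref{L:contract} and $\sigma\circ f_t=\sigma$.
\end{proof}

The next consequence is standard; in the language of \cite{BF} it is metric ergodicity.

\begin{cor}\label{C:metric}
If $\Gamma$ acts by isometries on a separable metric space $F$, then every invariant section with values in $F$ is almost everywhere constant. In particular, $\GL_2^+(\R)$ acts ergodically on every connected finite cover of $\cM$.
\end{cor}

\begin{proof}
Take $\delta$ to be the metric. The section is then essentially constant on almost every stable plaque. It is also invariant under positive dilations of $y$, so locally it depends only on $x$. By invariance under rotations, it also depends locally only on $y$. So it is locally constant up to null sets, and $\tM$ is connected.
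\end{proof}

\head{Spans along leaves.}
Say that a measurable family $E$ of subspaces of $V$ \emph{fills} a subspace $Y$ if $E\subset Y$ almost everywhere, while $\{E\subset Y'\}$ is null for every $Y'\subsetneq Y$. In this case $\dim Y$ independently chosen members of the family almost surely span $Y$.

Fix one of the two foliations. For a measurable subbundle $E\subset V$, let $\widehat E(m)$ be the smallest subspace $Y$ such that $\{E\subset Y\}$ has Lebesgue density $1$ at $m$ within the leaf of $m$. It exists because such subspaces are closed under intersection. The condition on $(m,Y)$ is Borel, so $\widehat E$ is measurable. Since diffeomorphisms preserve density points, $\widehat E$ inherits every symmetry of $E$ which preserves the foliation.

\begin{lem}\label{L:span}
Suppose $E$ is $g_t$-invariant. On almost every plaque, $\widehat E$ is almost everywhere equal to a single subspace, and $E$ fills this subspace.
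\end{lem}

\begin{proof}
Let $C$ be a set of positive measure in a plaque. Choose $Y$ of least dimension such that $C'=C\cap\{E\subset Y\}$ has positive measure. Then $E$ fills $Y$ on $C'$, and $\widehat E=Y$ at each density point of $C'$. By exhaustion, the plaque is a countable union of such pieces $C'$, up to a null set. It therefore suffices to show that $\widehat E(m)=\widehat E(m')$ almost surely.

In any box, enumerate measurably the countably many values which $\widehat E$ takes with positive measure on each plaque. The index of $\widehat E(n)$ in this list is a measurable integer-valued function of $n$. Apply Lusin's theorem to these functions, for finitely many boxes whose images cover a large compact subset of $\cM$. We get $r>0$ and a compact set of measure close to $1$, with the following property: two points of its preimage which are joined by a leafwise path of length less than $r$ have the same $\widehat E$. As in Lemma \ref{L:hopf}, it follows that $\widehat E(f_tm)=\widehat E(f_tm')$ with probability tending to $1$. Finally, $\widehat E\circ f_t=\widehat E$.
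\end{proof}

\subsection{Recovering a line bundle from its span}\label{SS:recover}
Let $k$ be any local field, and let $L\subset V$ be an invariant line subbundle. Put $Y=\widehat L$, for the stable foliation. Then $Y$ is $P$-invariant. Its dimension is a $P$-invariant function on $\cM$, so by Mautner's phenomenon and ergodicity it is almost everywhere a constant $d$.

Choose a continuous $\Gamma$-equivariant family of norms $\|\cdot\|_n$ on $V$, for $n\in\tM$, using a partition of unity. No growth condition is imposed on it.

\begin{prop}\label{P:decay}
The norm of the cocycle of $g_t$ on $\Hom(L,Y/L)$ tends to $0$ in measure as $t\to+\infty$.
\end{prop}

\begin{proof}
Work in a stable box. Let $|\cdot|$ be the maximum norm in some basis of $V$, and choose measurably $e(m)\in L(m)$ with $|e(m)|=1$. Put
\[
M_t(m)=\max\{\|v\|_{g_tm}: v\in Y(m),\ |v|\le1\}.
\]

We first show that $M_t(m)/\|e(m)\|_{g_tm}$ stays bounded in probability. Fix a typical plaque, so that $L$ fills a fixed space $Y$. The seminorms $\nu$ on $Y$ with maximum $1$ on the unit ball form a compact set for uniform convergence on that ball. Each vanishes only on a proper subspace, so $\nu(e(m))>0$ almost surely. By compactness,
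\[
\sup_\nu\ \operatorname{Prob}\bigl(\nu(e(m))\le\varepsilon\bigr)\longrightarrow0\quad\text{as }\varepsilon\to0.
\]
Given the plaque, $m'$ is independent of $m$, so we may take $\nu=\|\cdot\|_{g_tm'}/M_t(m')$. Integrating over plaques shows that $M_t(m')/\|e(m)\|_{g_tm'}$ is bounded in probability, uniformly in $t$. By Lemma \ref{L:contract} and invariance of $\mu$, the norms at $g_tm$ and $g_tm'$ agree within a factor $2$ with probability tending to $1$. This proves the claim.

Now apply Lemma \ref{L:hopf} to $L$, with $\delta_n(l,[v])=\|v\bmod l\|_n/\|v\|_n$. Since $\|e(m_j)\|_{g_tm}\le M_t(m)$, we obtain
\[
\|e(m_j)\bmod L(m)\|_{g_tm}\,/\,M_t(m)\longrightarrow0\quad\text{in probability},\qquad j=1,\dots,d.
\]
The vectors $e(m_1),\dots,e(m_d)$ almost surely form a basis of $Y(m)$, and this basis does not depend on $t$. Together with the claim, this gives
\[
\max_{v\in Y(m),\,|v|\le1}\ \frac{\|v\bmod L(m)\|_{g_tm}}{\|e(m)\|_{g_tm}}\longrightarrow0\quad\text{in probability.}
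\]
On the box, the left side bounds the norm in question up to a constant.
\end{proof}

Let $Y^\perp$ and $L^\perp$ denote the annihilators in the dual of $V$.

\begin{prop}\label{P:recover}
On almost every horocycle plaque, $Y^\perp$ fills $L^\perp$.
\end{prop}

\begin{proof}
Define $Z$ by $Z^\perp=\widehat{Y^\perp}$, for the horocycle foliation. By Lemma \ref{L:span}, we must show that $Z=L$. The same lemma shows that $Z$ is $u_s$-invariant and $Z\subset Y$. Also $L\subset Z$, because $L\subset Y$ and $L$ is constant on horocycles.

For $h\in P$ and small $s$ we have $u_sh\in Pu_{s'}$, where $s\mapsto s'$ is a local diffeomorphism fixing $0$. Thus $Y(u_shm)=Y(u_{s'}m)$, and so $Z(hm)=Z(m)$. Since $P$ and the $u_s$ generate $\cG$, the bundle $Z$ is invariant.

Let $c_t(m)$ be the norm of the cocycle of $g_t$ on $\Hom(L,Z/L)$. By Proposition \ref{P:decay}, $c_t\to0$ in measure as $t\to+\infty$. Let $r\in\cG$ be a lift of the rotation by a right angle, so that $rg_t=g_{-t}r$. Let $C(m)<\infty$ be the larger of the norms of the cocycle of $r$ at $m$ and of its inverse. Then
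\[
c_{-t}(rm)\le C(m)\,C(g_tm)\,c_t(m),
\]
so $c_{-t}\to0$ in measure as well. If $Z\ne L$, this contradicts $c_t(m)\,c_{-t}(g_tm)\ge1$.
\end{proof}

\section{Computing the algebraic hull}\label{S:compute}

\subsection{Points and lines}
Let $n\ge1$, and let $\ell=(a,b)\in\R^n\times\R^n$ denote the line $w=b+sa$ in the space of points $q=(s,w)\in\R\times\R^n$. For small $\varepsilon>0$ put
\[
I=(-\varepsilon,\varepsilon),\qquad \Omega=\{|a|,|b|<\varepsilon\},\qquad \Pi=\{(s,b+sa):s\in I,\ (a,b)\in\Omega\}.
\]
The \emph{pencil} of $q\in\Pi$ is the set of lines of $\Omega$ through $q$. The slope $a$ identifies it with a convex open subset of $\R^n$. The following result involves no dynamics, and is proved in Appendix \ref{S:app}.

\begin{thm}\label{T:lines}
Let $L:\Omega\to\bP(V)$ and $Y:\Pi\to\Gr(d,V)$ be measurable maps such that
\begin{enumerate}
\item[(a)] for almost every $q$, the family $L$ fills $Y(q)$ on the pencil of $q$;
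\item[(b)] for almost every $\ell$, the family $Y^\perp$ fills $L(\ell)^\perp$ on $\ell\cap\Pi$.
\end{enumerate}
Then, on some nonempty open subset of $\Omega$, the map $L$ agrees almost everywhere with a rational map if $k=\R$, and with a constant map if $k$ is non-archimedean.
\end{thm}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:rigid}]
By the Pl\"ucker embedding we may assume that $E=L$ is a line bundle. If $\dim T=2$, then $\tM$ is a single $\cG$-orbit and $L$ is flat. So let $\dim T=n+2$ with $n\ge1$.

Identify $T$ with $\R\times\R\times\R^n$ so that some point of $\tM$ has periods $x=(1,0,0)$ and $y=(0,1,0)$. Each nearby point is obtained in a unique way by applying a small element of $P$ to a point
\[
x=(1,s,b+sa),\qquad y=(0,1,a).
\]
Here $(a,b)$ are affine coordinates of the plane $\tau$, and the horocycle flow translates $s$. Hence $L$ is a function of $(a,b)$. The bundle $Y$ of \S\ref{SS:recover} is $P$-invariant and constant on stable plaques, so it is a function of $(s,b+sa)$. The slope $a$ is a submersion from each stable plaque to the corresponding pencil. Therefore Lemma \ref{L:span} gives (a), and Proposition \ref{P:recover} gives (b).

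Let $O\subset\tM$ be the open set of points $m$ near which $L=R_m\circ\tau$ almost everywhere, with $R_m$ rational if $k=\R$ and constant otherwise. By Theorem \ref{T:lines}, $O$ is nonempty. It is invariant under $\Gamma$ and $\cG$, so it is conull. The map $R_m$ is unique and locally constant in $m$. Thus $m\mapsto R_m$ is an invariant section with values in a countable $\Gamma$-set. By Corollary \ref{C:metric}, applied with the discrete metric, it is a single $\Gamma$-equivariant map $R$. This settles the non-archimedean case.

In the real case, the Zariski closure of the graph of $R$ is invariant under $\Gamma$, and hence under $G_{V\oplus T}$. So $R$ is equivariant for this group, and its domain of definition is invariant. By Theorem \ref{T:mono}, that domain is all of $\Gr^\circ$.
\end{proof}

From now on invariant subbundles are taken to be continuous, so the hull is defined at every point. Restricting them shows that $A_V(\cM')\subset A_V(\cM)$ whenever $\cM'\subset\cM$.

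\begin{remark}
Let $\phi$ be an invariant section of a real flat bundle $V$. Applying the theorem to the line $[\phi:1]\subset V\oplus\R$, and using homogeneity of $\Gr^\circ$, shows that $\phi$ comes from a regular map $\Gr^\circ\to V$. That is, $\phi$ is a polynomial in $(x\wedge y)/\langle x,y\rangle$. For tensor constructions on $H^1$ this recovers \cite[Thm.~7.7]{Fi1}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T:hull}]
In case (ii), the invariant lines in tensor constructions are exactly the flat ones, and their common stabilizer is $G_V$.

In case (i), let $S\subset G_{V\oplus T}$ be the stabilizer of $\tau(m)$, and let $\bar S$ be its image in $\GL(V)$. By Theorem \ref{T:rigid}, an invariant line in a tensor construction has the form $R\circ\tau$ with $R$ equivariant. Its fiber at $m$ is thus fixed by $S$, and $\bar S\subset A_V$. Conversely, let $l$ be a line with stabilizer $\bar S$ in a tensor construction. The formula $R(g\tau(m))=gl$ defines an equivariant real regular map on $\Gr^\circ=G_{V\oplus T}/S$. Then $R\circ\tau$ is an invariant line bundle with fiber $l$ at $m$, so $A_V\subset\bar S$.

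Finally, the kernel $N$ of $G_{V\oplus T}\to G_V$ is a normal subgroup of $G_T$. If its image in the simple group $\PSp(p(T))$ is trivial, we have the stated factorization. Otherwise the identity component $N^0$ surjects onto $\Sp(p(T))$, and it contains $[N^0,U]=U$. Then $N$ is transitive on $\Gr^\circ$, so $G_{V\oplus T}=NS$ and $\bar S=G_V$.
\end{proof}

\section{Algebraic hulls along limits}\label{S:limits}

\subsection{Setup}
There are countably many affine invariant submanifolds, and a sequence of them in $\cM$ equidistributes if no subsequence stays in a proper one \cite[Prop.~2.16, Thm.~2.3]{EMM}. So for the first part of Theorem \ref{T:limit} it suffices to take an equidistributing sequence $\cM_i\subset\cM$, and to show that $A_i=A_V(\cM_i)$ has the same dimension as $A=A_V(\cM)$ for large $i$.

We may pass to a connected finite cover of $\cM$, and to components of the preimages of the $\cM_i$. By Theorem \ref{T:hull}, this does not change the dimensions of the hulls. The new sequence still equidistributes, because any limit measure is invariant and absolutely continuous, and the cover is ergodic. By \cite{Fi2} we may thus assume that the maps $\cM_i\to\cM$ are morphisms of smooth quasi-projective varieties. In particular $\Gamma$ is finitely generated. Let $\Gamma_i\subset\Gamma$ be the image of $\pi_1(\cM_i)$.

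\begin{lem}\label{L:H1}
For large $i$, the image of $\Gamma_i$ in $H_1(\cM,\mathbb Z)$ has finite index.
\end{lem}

\begin{proof}
We use the following results of Deligne \cite[\S3.2]{Del}. The first cohomology of a smooth quasi-projective variety has a functorial mixed Hodge structure, with types among $(1,0)$, $(0,1)$, $(1,1)$. Holomorphic $1$-forms with logarithmic poles at infinity are closed, pull back to such forms, and map isomorphically onto the step $F^1$ of the Hodge filtration.

Suppose that $H^1(\cM,\C)\to H^1(\cM_i,\C)$ has a kernel for infinitely many $i$. The kernel is a mixed Hodge substructure, so it meets $F^1$. Thus a nonzero logarithmic form $\alpha_i$ vanishes on $\cM_i$. After scaling and passing to a subsequence, $\alpha_i\to\alpha\ne0$. As the $\cM_i$ become dense, $\alpha$ vanishes along all $\GL_2^+(\R)$-orbits. A primitive of $\alpha$ on $\tM$ is then an invariant section, for an action of $\Gamma$ on $\C$ by translations. It is constant by Corollary \ref{C:metric}, a contradiction.
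\end{proof}

The next lemma is the argument of the first proof of \cite[Thm.~5.2]{EFW}.

\begin{lem}\label{L:furst}
Let $W$ be a continuous vector bundle on $\cM$, over a local field of characteristic $0$, with a continuous linear action of $\cG$. Suppose that $W$ has an invariant line subbundle over infinitely many $\cM_i$. Then over $\cM$ either
\begin{enumerate}
\item there is a measurable invariant field of nonempty finite sets of proper nonzero subspaces of $W$, or
\item the projectivized cocycle reduces measurably to a compact subgroup of $\PGL(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
Work over the area one locus. The line bundles lift the affine measures of the $\cM_i$ to invariant measures on $\bP(W)$. A weak limit of these disintegrates into an invariant field of probability measures on the fibers over $\cM$. The orbits of $\PGL(W)$ on probability measures are locally closed \cite[Thm.~3.2.6]{Zi}. By ergodicity, the cocycle therefore reduces to the stabilizer of one measure. By Furstenberg's lemma \cite[Cor.~3.2.2]{Zi}, this stabilizer is compact or has a finite orbit on the proper nonzero subspaces.
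\end{proof}

In case (1) the hull permutes the subspaces. Indeed, the product of the Pl\"ucker lines of those of a given dimension is an invariant line in a tensor construction.

\begin{lem}\label{L:list}
A connected semisimple real algebraic group $S$ has finitely many nontrivial irreducible real representations such that every proper algebraic subgroup $H$ fixes a line in one of them.
\end{lem}

\begin{proof}
We first find, in one of finitely many representations, a subspace which is invariant under $H$ but not under $S$. If the Lie algebra of $H$ is not an ideal, it is such a subspace. Otherwise $H$ has finite image in an adjoint $\R$-simple quotient $S_1$. By Jordan's theorem this image has an abelian subgroup of index at most $J=J(S)$. So it has a nonzero invariant subspace of dimension at most $2J$ in a fixed irreducible representation of $S_1$ of dimension greater than $2J$.

The top exterior power of the subspace is a line fixed by $H$ and not by $S$. It projects nontrivially to some nontrivial summand of a fixed decomposition into irreducibles.
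\end{proof}

\subsection{The semisimple case}

\begin{proof}[Proof of Theorem \ref{T:limit} for semisimple $V$]
We may add $p(T)$ to $V$ as a summand, and assume that the reductive group $G=G_V$ is connected. Since symplectic groups are simply connected, $G=\Sp(p(T))\times G'$, where $G'$ is the kernel of the action on $p(T)$. The unipotent radical of $G_{V\oplus T}$ acts trivially on $V$ and surjects onto $U$. The group $U$ is transitive on the planes of $T$ above a given nondegenerate plane of $p(T)$. Hence, with $\dim p(T)=2r$, Theorem \ref{T:hull} gives
\[
A=\Sp_2\times\Sp_{2r-2}\times G'.
\]
The hulls of $\cM$ at different points are conjugate under $G(\R)$, and we use this to regard all $A_i$ as subgroups of $A$.

Consider three quotients of $A$: its abelianization $A^{ab}$, and the products $A^{nc}$ and $A^c$ of the noncompact and compact $\R$-simple factors of its adjoint group. Their real Lie algebras pairwise have no common nonzero quotient. By Goursat's lemma, it suffices to show that $A_i$ surjects onto each of them for large $i$.

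Both $A^{ab}$ and $A^c$ are quotients of $G$, and no subgroup of either surjects onto a split group $\PSp$. By Theorem \ref{T:hull} for $\cM_i$, the image of $A_i$ in each of them is the Zariski closure of the image of $\Gamma_i$.

\head{The abelian quotient.}
The group $A^{ab}$ is connected, so the image of $\Gamma_i$ in it is Zariski dense for large $i$, by Lemma \ref{L:H1}.

\head{The noncompact quotient.}
Suppose that infinitely many $A_i$ fail to surject onto $A^{nc}$. By Lemma \ref{L:list}, infinitely many of them fix a line in one nontrivial irreducible representation $W$ of $A^{nc}$. The space $G/A$ consists of the nondegenerate planes in $p(T)$. Pull back the homogeneous bundle $G\times_AW$ by $p\circ\tau$. This gives a continuous bundle on $\cM$ with an action of $\cG$, whose hulls over $\cM$ and $\cM_i$ are the images of $A$ and $A_i$. So Lemma \ref{L:furst} applies. Case (1) is impossible because $A$ is connected and $W$ is irreducible. Case (2) is impossible because the image of $A$ in $\PGL(W)$ is noncompact.

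\head{The compact quotient.}
Here we change the local field. Suppose that infinitely many $\Gamma_i$ are not dense in $A^c$. Lemma \ref{L:list} gives lines on which they act by signs. Square these lines, complexify, and project to a nontrivial irreducible summand. We find that infinitely many $\Gamma_i$ fix a nonzero vector in one nontrivial irreducible complex representation $W$ of $A^c$.

The image of $\Gamma$ in $\SL(W)$ is infinite and finitely generated, so by Schur's theorem it has an element of infinite order. All its elements are diagonalizable, so some eigenvalue $\lambda$ is not a root of unity. The field generated by $\lambda$ and the matrix entries of $\Gamma$ is finitely generated. By a lemma of Tits \cite[Lemma 4.1]{Tit}, it embeds in a local field $k$ so that $|\lambda|\ne1$. We may take $k$ to be $\C$ or non-archimedean.

Let $W_k$ be the resulting flat bundle. Its monodromy is unbounded in $\PGL(W_k)$, since determinants are $1$. Three properties survive the change of field: infinitely many $\Gamma_i$ fix a nonzero vector, finite index subgroups of $\Gamma$ act absolutely irreducibly, and each element of $\Gamma$ acts semisimply. By the first, Lemma \ref{L:furst} applies to $W_k$.

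The hull of $W_k$, viewed as a real bundle if $k=\C$, is the Zariski closure of its monodromy. For non-archimedean $k$ this is Theorem \ref{T:hull}(ii). For $k=\C$, the exception in Theorem \ref{T:hull}(i) cannot occur: algebraic homomorphisms preserve semisimplicity of elements, while Theorem \ref{T:mono} provides a nontrivial unipotent. So in case (1) the group $\Gamma$ would permute finitely many proper nonzero subspaces, contrary to the second property.

In case (2) there is an invariant section with values in $\PGL(W_k)/C$, with $C$ compact. This space has an invariant metric, so the section is constant by Corollary \ref{C:metric}. Then the monodromy is bounded, again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:dense}]
Let $V$ be a faithful real representation of $K$. Then $A_V(\cM)=K$ by Theorem \ref{T:hull}. Since $K$ is connected, $A_V(\cM')=K$ for $\cM'\not\subset\cB$. But $A_V(\cM')$ lies in the closure of the image of $\pi_1(\cM')$.
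\end{proof}

\subsection{The relative case and sharpness}

\begin{proof}[End of the proof of Theorem \ref{T:limit}]
The hull of a flat subbundle of $H^1_{rel}$ is a quotient of that of $H^1_{rel}$, so take $V=H^1_{rel}$. Pass to a finite cover on which the zeros are labeled. The kernel of $A\to A_{H^1}(\cM)$ is then unipotent. By \cite[Thm.~1.3]{EFW}, for large $i$ the group $A_i$ contains a normal algebraic subgroup of $A^0$ with compact quotient. Such a subgroup contains all unipotent elements, and hence the kernel. The bundle $H^1$ is semisimple \cite{AEM}, so the image of $A_i$ in $A_{H^1}(\cM)$ has finite index for large $i$, by the previous case. Hence $A_i$ has finite index in $A$.

It remains to show that equality can fail. For $X\in\cH(1,1)$, let $\widehat X\to X$ be the unramified cover with deck group $D=H_1(X,\F_2)$. These covers form an affine invariant submanifold $\cM$ in genus $17$; we do not label the zeros. If $X$ is not a torus cover, then $D$ is the full group of translation automorphisms of $\widehat X$, since the quotient by a larger group would be a torus covered by $X$. So monodromy on $\cM$ normalizes $D$, and permutes the fifteen rank $2$ summands of $H^1(\widehat X,\R)$ indexed by the nonzero characters in $H^1(X,\F_2)$.

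This permutation action is transitive, since $\pi_1(\cH(1,1))$ surjects onto the mapping class group. Theorem \ref{T:hull}, applied to the permutation representation, shows that $A_{H^1}(\cM)$ is also transitive on the summands. Now let $X$ be square-tiled, and let $\cM'\subset\cM$ be the closed orbit of $\widehat X$. The tautological plane of $X$ is rational, and its integral points reduce to a plane in $H^1(X,\F_2)$. The monodromy of $\cM'$ preserves the three corresponding summands as a set, so $A_{H^1}(\cM')\ne A_{H^1}(\cM)$. The union of these $\cM'$ is dense in $\cM$.
\end{proof}

\appendix
\section{Regularity of measurable functions of lines}\label{S:app}

This appendix proves Theorem \ref{T:lines}. Put $N=\dim V$. By (a) and (b), almost every $N$-tuple of lines $\ell_j$ through a typical point $q$, and almost every $N$-tuple of points $q_j$ on a typical line $\ell$, satisfy
\begin{equation}\label{E:tuples}
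Y(q)=\sum_jL(\ell_j),\qquad L(\ell)=\bigcap_jY(q_j).
\end{equation}
In the first two subsections $k=\R$.

\subsection{Differentiability}
Let $W^\sigma$ denote the $L^2$ Sobolev space of order $\sigma\ge0$. The X-ray transform and its adjoint are
\[
Xf(a,b)=\int f(s,b+sa)\,ds,\qquad X^*h(s,w)=\int h(a,w-sa)\,da .
\]
We recall the proof of their smoothing property.

\begin{lem}\label{L:xray}
Both $X$ and $X^*$ send compactly supported functions in $W^\sigma$ to $W^{\sigma+1/2}_{loc}$.
\end{lem}

\begin{proof}
The partial Fourier transforms of $Xf$ in $b$ and of $X^*h$ in $w$ are $\hat f(-a\cdot\eta,\eta)$ and $\hat h(s\eta,\eta)$. We have
\begin{align*}
|\eta|\int_{|a|\le C}|\hat f(-a\cdot\eta,\eta)|^2\,da&\lesssim\int|\hat f(\zeta,\eta)|^2\,d\zeta,\\
|\eta|\int|\hat h(s\eta,\eta)|^2\,ds&\lesssim\int|\hat h(\xi,\eta)|^2\,d\xi .
\end{align*}
The first is a change of variable. The second follows from Plancherel's theorem in the component of $a$ along $\eta$, and Cauchy--Schwarz in the other components, in which $h$ has bounded support. For $\sigma=0$ this gives half a derivative in $b$, respectively $w$. For the other variables we use
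\[
\partial_{a_j}Xf=\partial_{b_j}X(sf),\qquad \partial_sX^*h=-\sum_j\partial_{w_j}X^*(a_jh).
\]
Let $u$ be $Xf$ times a cutoff in $a$, or $X^*h$ times a cutoff in $s$, and let $\theta$ be the frequency dual to that variable. The identities give $|\theta||\hat u|\lesssim(1+|\eta|)\sum|\hat u_j|$, with finitely many $u_j$ of the same form as $u$. By Cauchy--Schwarz, $|\theta||\hat u|^2$ is integrable. This proves the case $\sigma=0$.

The same identities, together with the fact that $X$ and $X^*$ intertwine $\partial_b$ and $\partial_w$, give all integer $\sigma$. Interpolation gives the rest.
\end{proof}

The space $\cA^\sigma=W^\sigma_{loc}\cap L^\infty_{loc}$ is an algebra \cite[Cor.~2.86]{BCD}. Call a measurable family of subspaces of constant dimension \emph{$\sigma$-regular} if it is spanned almost everywhere by countably many sections with coordinates in $\cA^\sigma$. The sections are allowed to vanish. Every measurable family is $0$-regular.

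\begin{prop}\label{P:smooth}
The family $L$ is $\sigma$-regular for all $\sigma$.
\end{prop}

\begin{proof}
If a family $E$ of dimension $r<N$ is $\sigma$-regular, then so is $E^\perp$. Indeed, $E^\perp$ is spanned by the functionals
\[
v\longmapsto\det(e_1,\dots,e_r,v,v_1,\dots,v_{N-r-1}),
\]
where the $e_i$ range over the spanning sections and the $v_j$ over a basis of the ambient space. Their coefficients are polynomials in the $e_i$.

Suppose that $L$ is $\sigma$-regular, with spanning sections $e_i$. Let $\chi$ range over a countable set of smooth functions dense in $C_c(\Omega)$. By (a), the vectors $X^*(\chi e_i)(q)$ lie in $Y(q)$ for almost every $q$. A functional which kills all of them kills $L$ almost everywhere on the pencil of $q$, and hence kills $Y(q)$. So these vectors span $Y(q)$. By Lemma \ref{L:xray}, $Y$ is $(\sigma+\frac12)$-regular, and therefore so is $Y^\perp$.

The same argument, using $X$ and (b), shows that $L^\perp$ is $(\sigma+1)$-regular. Hence so is $L$, and the result follows by induction.
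\end{proof}

\subsection{Rationality}
We need a classical fact, see \cite[Ch.~IX]{BM}.

\begin{lem}\label{L:sep}
Let $f$ be a continuous function on a product of intervals which is rational in each variable separately. Then $Q_1=fQ_2$ for some polynomials with $Q_2\ne0$.
\end{lem}

\begin{proof}
Write the variables as $(u,v)$ with $v\in\R$. By induction, $f(\cdot,v)$ satisfies such a relation for each $v$. For infinitely many $v$, the degrees are at most some fixed $D$. Consider the rows $(u^\alpha,u^\alpha f(u,v))_{|\alpha|\le D}$, indexed by $u$, with entries in $\R(v)$. Their maximal minors vanish at infinitely many $v$, hence identically. A nonzero vector over $\R[v]$ annihilating all the rows gives the relation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lines} for $k=\R$]
By Proposition \ref{P:smooth} and Sobolev embedding, on some nonempty open set $L$ is spanned almost everywhere by a nowhere vanishing $C^d$ map $e$. We restrict to this set. The derivatives along the pencil of $(s,w)$ are $D_j=\partial_{a_j}-s\partial_{b_j}$. By (a), for almost every $q$ the map $e$ and its derivatives along the pencil lie in $Y(q)$.

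Fix such a $q$, and let $J_i$ be the span of the derivatives of order at most $i$. On some open subset of the pencil, the dimensions of $J_0\subset\dots\subset J_d$ are constant. They lie between $1$ and $d$, so $J_i=J_{i+1}$ for some $i<d$. Then $J_i$ is locally constant and contains $e$, so it equals $Y(q)$ by (a). Thus there are multi-indices such that
\[
\Phi(s,a,b)=D^{\alpha_1}e\wedge\dots\wedge D^{\alpha_d}e\in\Lambda^dV
\]
is nonzero at some point $(s_0,a_0,b_0)$.

The map $\Phi$ is continuous, and it is a polynomial in $s$. Near $(s_0,a_0,b_0)$ it gives the Pl\"ucker coordinates of $Y(s,b+sa)$ almost everywhere. So near $(s_0,b_0+s_0a_0)$ the map $Y$ has a continuous representative, which is rational on every line with slope close to $a_0$. Choose $n+1$ independent such directions as coordinate axes. By Lemma \ref{L:sep}, $Y$ is rational near this point.

Finally, fix generic $s_1,\dots,s_N$ near $s_0$. By \eqref{E:tuples} we have $L(a,b)=\bigcap_jY(s_j,b+s_ja)$ almost everywhere near $(a_0,b_0)$, and the right side is rational.
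\end{proof}

\subsection{The non-archimedean case}

\begin{proof}[Proof of Theorem \ref{T:lines} for non-archimedean $k$]
Let $\ell=(a,b)$ range over a small ball about $0$. Fix disjoint compact intervals $I_1,I_2\subset I$. Make the following independent uniform choices, with all indices running from $1$ to $N$. Choose points on $\ell$ with parameters $s_i\in I_1$. Through them choose lines with slopes $a_{ij}$ in a small ball about $0$. On these lines choose points with parameters $s_{ijl}\in I_2$. The last points are
\[
q_{ijl}=\bigl(s_{ijl},\ b+s_ia+(s_{ijl}-s_i)a_{ij}\bigr).
\]
Each depends continuously on $\ell$, and its law has a density bounded independently of $\ell$. By Lusin's theorem for $Y$, the joint law $\lambda_\ell$ of the spaces $Y(q_{ijl})$ is weakly continuous in $\ell$.

Let $\cD\subset\Gr(d,V)^{N^3}$ be the set on which the three successive operations in
\[
h\bigl((Y_{ijl})\bigr)=\bigcap_i\sum_j\bigcap_lY_{ijl}
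\]
produce spaces of dimensions $1$, $d$ and $1$. It is locally closed, and $h:\cD\to\bP(V)$ is continuous. By \eqref{E:tuples} and Fubini's theorem, $\lambda_\ell$ is concentrated on $h^{-1}(L(\ell))$ for almost every $\ell$. By continuity, every $\lambda_\ell$ is supported on $\overline\cD$.

The space $\overline\cD$ is compact and totally disconnected, and $\cD$ is open in it. So there are a set $K\subset\cD$, open and closed in $\overline\cD$, and a ball $B$ of lines on which $\lambda_\ell(K)>0$. For each open and closed set $C\subset\bP(V)$, the function
\[
\ell\longmapsto\lambda_\ell(K\cap h^{-1}C)/\lambda_\ell(K)
\]
is continuous on $B$, and equals the indicator of $\{L\in C\}$ almost everywhere. Since $B$ is connected, it is constant. Countably many such sets $C$ separate the points of $\bP(V)$, so $L$ is almost everywhere constant on $B$.
\end{proof}

\end{document}
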